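\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\begin{document}
\title[The local $Tb$ theorem with sharp exponents]{The local non-homogeneous $Tb$ theorem in UMD spaces, with sharp exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

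\begin{abstract}
We prove a local non-homogeneous $Tb$ theorem for operator-valued kernels on an arbitrary UMD space, removing the lattice and cotype hypotheses of Hyt\"onen and V\"ah\"akangas. The testing functions need only be controlled in $L^p$ and $L^q$, and their images in $L^{q'}$ and $L^{p'}$ on their own cubes, provided that $(d-1)(1/p+1/q-1)\le1$, where $d$ is the order of growth of the measure. This range is new even for scalar kernels and Lebesgue measure, and in that case we show that it is the largest possible. In particular, Hofmann's local $Tb$ problem has a positive answer in dimensions one and two, and a negative answer in every higher dimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Background and motivation}
A local $Tb$ theorem derives the boundedness of a singular integral from its action on a family of functions $b_Q$ indexed by cubes. The first such theorem is due to Christ \cite{Christ}, and Nazarov, Treil and Volberg \cite{NTV} proved one for non-doubling measures. Hyt\"onen and V\"ah\"akangas \cite{HV}, building on Hyt\"onen's global theorem \cite{H}, extended the latter to kernels with values in $\cL(X)$. Their result has two kinds of restrictions. First, $X$ must be a UMD function lattice, and the images of the testing functions must take values in UMD function lattices of cotype $2$; the need for the lattice structure is left open there. Second, both $b_Q$ and $Tb_Q$ must be uniformly bounded.

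For scalar kernels, the second restriction has since been studied at length. Auscher, Hofmann, Muscalu, Tao and Thiele \cite{AHMTT} had shown for dyadic model operators that it suffices to control the averages on $Q$ of $|b^1_Q|^p$, $|Tb^1_Q|^{q'}$, $|b^2_Q|^q$ and $|T^*b^2_Q|^{p'}$, for any $p,q\in(1,\infty)$. Hofmann \cite[Section 3.3.1]{Hof} asked whether this remains true for Calder\'on--Zygmund operators. It does for Lebesgue measure when $1/p+1/q\le1$ \cite{AR,AY}, and for non-doubling measures when $p=q=2$ \cite{LM}. Hyt\"onen and Nazarov \cite{HN} reached all exponents for Lebesgue measure by testing the images on $2Q$ in place of $Q$. Without this `buffer', the best known range for $p,q\le2$ and measures of order $d$ is
\begin{equation}\label{old}
\frac1p+\frac1q<1+\frac1{d\max\{p,q\}}.
\end{equation}
It is due to Martikainen, Mourgoglou and Tolsa \cite{MMT} for antisymmetric kernels, and to Merlo, Mourgoglou and Puliatti \cite{MMP} for general scalar kernels, even on metric spaces. The last paper records the full range as open.

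We remove both restrictions from the theorem of \cite{HV}, and we determine exactly for which exponents Hofmann's question has a positive answer.

\subsection*{Calder\'on--Zygmund operators}
We use the supremum norm on $\R^N$, so that the closed ball $B(x,r)$ is a cube. Let $\mu$ be a Borel measure with $\mu(B(x,r))\le r^d$ for all $x$ and $r$, where $0<d\le N$. Let $X$ be a UMD space and $\alpha\in(0,1]$. We consider kernels $K(x,y)\in\cL(X)$ for which each of the families
\begin{equation}\label{kernel}
\begin{gathered}
|x-y|^dK(x,y),\qquad
\frac{|x-y|^{d+\alpha}}{|x-x'|^\alpha}\big(K(x,y)-K(x',y)\big),\\
\frac{|x-y|^{d+\alpha}}{|x-x'|^\alpha}\big(K(y,x)-K(y,x')\big),
\end{gathered}
\end{equation}
where $0<2|x-x'|\le|x-y|$, has $\mathcal R$-bound at most $1$. A \emph{Calder\'on--Zygmund operator} is an operator $T$, bounded on $L^s(\mu;X)$ for some $s\in(1,\infty)$, such that $Tf(x)=\int K(x,y)f(y)\,d\mu(y)$ off the support of $f$. As in \cite{HV}, boundedness is assumed only qualitatively, and the problem is to estimate the norm.

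\subsection*{Testing functions}
Let $Y\subset\cL(X)$ and $Z\subset\cL(X^*)$ be UMD spaces whose unit balls are $\mathcal R$-bounded sets of operators. For a scalar function $b$, we say that $Tb$ is $Y$-valued on $Q$ if there is a $Y$-valued function, denoted by $Tb$, with $T(b\xi)=(Tb)\xi$ on $Q$ for all $\xi\in X$.

A \emph{$(p,q)$-accretive system} for $T$, with constant $A$, assigns to each cube $Q$ two bounded scalar functions $b^1_Q,b^2_Q$ that vanish outside $Q$, such that $Tb^1_Q$ is $Y$-valued and $T^*b^2_Q$ is $Z$-valued on $Q$, and
\begin{equation}\label{test}
\begin{gathered}
\int b^1_Q\,d\mu=\int b^2_Q\,d\mu=\mu(Q),\\
\int_Q\big(|b^1_Q|^p+|Tb^1_Q|_Y^{q'}+|b^2_Q|^q+|T^*b^2_Q|_Z^{p'}\big)\,d\mu\le A\mu(Q).
\end{gathered}
\end{equation}
The suprema of the testing functions never enter the estimates. For an integral operator with a bounded scalar kernel, which is the setting of \cite{HN}, their finiteness can always be arranged by truncation.

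Here is our main result.

\begin{thm}\label{main}
Let $X$ be a UMD space, and let $p,q\in(1,\infty)$ satisfy
\begin{equation}\label{range}
(d-1)\Big(\frac1p+\frac1q-1\Big)\le1.
\end{equation}
If a Calder\'on--Zygmund operator $T$ has a $(p,q)$-accretive system with constant $A$, then for every $s\in(1,\infty)$
\[
\|T\|_{\cL(L^s(\mu;X))}\le C(N,d,\alpha,p,q,s,A,X,Y,Z).
\]
\end{thm}

The case $p=q=2$ already contains the operator-valued theorem of \cite{HV}, with no lattice or cotype assumption on any of $X,Y,Z$. Condition \eqref{range} holds for all $p,q$ when $d\le2$. For $p=q$ and $d>2$ it reads $p\ge2-2/d$, whereas \eqref{old} reads $p>2-1/d$. Our second theorem shows that nothing more is true.

\begin{thm}\label{counter}
Let $\mu$ be Lebesgue measure on $\R^N$, let $d=N$, and suppose that $p,q\in(1,\infty)$ violate \eqref{range}. Then there are a constant $A$ and integral operators of arbitrarily large $L^2$ norm, with real kernels in $C^1_c(\R^{2N})$ satisfying \eqref{kernel}, each of which has a $(p,q)$-accretive system with constant $A$.
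\end{thm}

Thus Hofmann's conditions on $\R^N$ control the operator norm if and only if $(N-1)(1/p+1/q)\le N$. The same holds when only dyadic cubes are tested; see Remark \ref{dyadic}. In particular, the buffer of \cite{HN} can be dropped in the plane, but not in $\R^3$ when $p=q<4/3$. We do not address the sharpness of \eqref{range} for non-integer $d$, nor the optimality of the remaining assumptions on $Y$ and $Z$.

\subsection*{Organization of the paper}
Section \ref{prep} collects the tools. In Section \ref{cutting} we show that a cube can be cut so that the testing functions interact absolutely across the cut; this is the only use of \eqref{range}. Section \ref{core} estimates $T$ between big pieces of two cubes, and Section \ref{synthesis} deduces Theorem \ref{main}. The use of big pieces in local $Tb$ theorems comes from \cite{MMV,MMT}. Our pieces for $T$ and $T^*$ need not meet, so that antisymmetry is not required. Each piece involves a single testing function, so that the dual square function estimate which called for a lattice in \cite{HV} does not arise. Sections \ref{models} and \ref{sharp} prove Theorem \ref{counter}.

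\section{Preparations}\label{prep}

\subsection*{Notation}
Put $\sigma=1/p+1/q-1$. Until the end of Section \ref{synthesis} the hypotheses of Theorem \ref{main} are in force, and constants may depend on the parameters listed there. Dualities are bilinear. We write $M$ for the centred maximal operator of $\mu$, which is of weak type $(1,1)$, and
\[
T_rf(x)=\int_{|x-y|>r}K(x,y)f(y)\,d\mu(y).
\]
Non-homogeneous Calder\'on--Zygmund theory gives
\begin{equation}\label{extrap}
\|T\|_{\cL(L^s(\mu;X))}\le C_s\Theta\quad(1<s<\infty),\qquad
\Theta:=1+\|T\|_{\cL(L^2(\mu;X))}<\infty.
\end{equation}
See \cite[Chapter 2]{Tolsa}, and \cite{GCM} for operator-valued kernels. (The underlying weak $(1,1)$ estimate is proved in the same way from any initial exponent.)

We refer to \cite{HNVW} for standard facts on UMD spaces and $\mathcal R$-bounds. Let $\cT$ be the strongly closed absolutely convex hull of the identity, the families \eqref{kernel}, the unit ball of $Y$, and the adjoints of the unit ball of $Z$. Since $X$ is reflexive and $K$-convex, both $\cT$ and the set $\cT^*$ of its adjoints are $\mathcal R$-bounded.

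If $f,g$ are bounded and boundedly supported with $|f||g|=0$, then $\langle Tf,g\rangle$ is given by the kernel whenever $\iint|f(y)||g(x)||x-y|^{-d}\,d\mu\,d\mu<\infty$. This follows by exhausting $\{f\ne0\}$ and $\{g\neq0\}$ by compact sets.

We use the random dyadic systems $\D=\D(\omega)$ of Nazarov, Treil and Volberg, as described in \cite[Section 2]{HV}. We write $\D_k$ for the cubes of side length $2^{-k}$, so that generations get finer as $k$ grows. Each $\D_k$ is a uniformly distributed translate of the standard grid.

\subsection*{Regular cubes}
With a large $D=D(N)$, call a cube $Q$ \emph{regular} if
\[
0<\mu(3Q)\le D\mu(Q),\qquad \mu(Q\setminus(1-t)Q)\le Dt\mu(Q)\quad(0<t<1).
\]
Testing functions will be used on regular cubes only.

\begin{lem}\label{regular}
For $\mu$-a.e.\ $x$ and every $r>0$ there is a regular cube $B(x,r')$ with $r'\le r$ such that, for all $\phi$,
\[
\int_{r'<|x-y|\le r}\frac{|\phi(y)|}{|x-y|^d}\,d\mu(y)\lesssim M\phi(x).
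\]
\end{lem}

\begin{proof}
Let $r_j=8^{-j}r$ and $m_j=\mu(B(x,r_j))$. The lower $N$-dimensional density of $\mu$ is positive $\mu$-a.e., so there is a least $j\ge1$ with $m_{j-1}\le16^Nm_j$. Apply the weak $(1,1)$ maximal inequality on the line to the distribution of $|y-x|$ under $\mu|_{B(x,r_{j-1})}$. It gives $r'\in[r_j,2r_j]$ such that $B(x,r')$ is regular. For $i<j$ we have $m_i\le16^{-iN}r^d\le2^{-i}r_i^d$, and the estimate follows by summing over annuli.
\end{proof}

\subsection*{Randomized sums}
Let $\nu$ be a $\sigma$-finite measure. For a finite sequence $v_k$ in $L^2(\nu;X)$ or $L^2(\nu;X^*)$, write
\[
[v_k]=\Big\|\sum_k\eps_kv_k\Big\|_{L^2(\nu\otimes\Prob)},
\]
with independent random signs $\eps_k$. Then $|\sum_k\int\langle v_k,z_k\rangle\,d\nu|\le[v_k][z_k]$, and $[a_kv_k]\lesssim[v_k]$ if the functions $a_k$ take values in $\cT$. For the conditional expectations $E_k$ of a filtration we have Stein's inequality $[E_kv_k]\lesssim[v_k]$. We write $F_k=E_kF$ and $\Delta F_k=F_k-F_{k-1}$. The UMD property says that $[\Delta F_k]\eqsim\|\sum_k\Delta F_k\|_2$.

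Since $X$ and $X^*$ have finite cotype, \cite[Proposition 11.4]{H} provides $\theta>0$ with the following property. Suppose that the $v_k$ do not depend on $\omega$, and that $\chi_k(x,\omega)\in\{0,1\}$ satisfies $\Prob(\chi_k(x,\cdot)=1)\le t$ for all $x$ and $k$. Then
\begin{equation}\label{cotype}
\E[\chi_kv_k]\lesssim t^\theta[v_k].
\end{equation}

The next lemma is a variant of the tangent martingale trick of \cite{H}.

\begin{lem}\label{couple}
Let $\mathcal A_k$ be successively finer countable partitions into sets of finite positive $\nu$-measure. Let $\gamma_k$ be a measure on $\bigcup_{S\in\mathcal A_{k-1}}S\times S$ with both marginals at most $\nu$, and let $a_k(x,y)\in\cT$. If $v_k$ and $z_k$ are constant on the sets of $\mathcal A_k$, then
\[
\Big|\sum_k\int\big\langle a_k(x,y)(v_k(y)-v_k(x)),z_k(x)\big\rangle\,d\gamma_k\Big|\lesssim[v_k][z_k].
\]
\end{lem}

\begin{proof}
On $S\times S$, the two marginals of $\gamma_k$ fall short of $\nu|_S$ by measures of equal mass. Add to $\gamma_k$ a multiple of their product, and multiply $a_k$ by the density of the old measure with respect to the new one. We may thus assume that both marginals equal $\nu$.

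Choose independent random pairs $(x_{k,S},y_{k,S})$ with laws $\gamma_k|_{S\times S}/\nu(S)$, and put $(x_k,y_k)(\zeta)=(x_{k,S},y_{k,S})$ for $\zeta\in S\in\mathcal A_{k-1}$. The sum equals
\[
\E\int\sum_k\big\langle a_k(x_k,y_k)(v_k(y_k)-v_k(x_k)),z_k(x_k)\big\rangle\,d\nu(\zeta),
\]
and so is bounded by $C\,\E\big(([v_k(y_k)]+[v_k(x_k)])[z_k(x_k)]\big)$. McConnell's decoupling theorem \cite{McC}, in the form \cite[Theorem 6.1]{H}, states that $\E[v_k(y_k)]^2\eqsim[v_k]^2$ whenever the $y_{k,S}$ are independent with laws $\nu|_S/\nu(S)$. It applies to all three brackets.
\end{proof}

We also need a standard paraproduct estimate, whose proof by summation by parts goes back to Bourgain. It holds equally for scalar $\beta$, and for $(Z,X^*)$ in place of $(Y,X)$.

\begin{lem}\label{para}
With $k\ge1$, we have $[\Delta\beta_kF_{k-1}]\lesssim\|\beta\|_{L^4(\nu;Y)}\|F\|_{L^4(\nu;X)}$.
\end{lem}

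\begin{proof}
Put $\gamma_k=\sum_{i=1}^k\eps_i\Delta\beta_i$. For every choice of signs, the UMD property of $Y$ and Doob's inequality give $\|\sup_k|\gamma_k|_Y\|_4\lesssim\|\beta\|_4$. Now
\[
\sum_{k=1}^n\eps_k\Delta\beta_kF_{k-1}=\gamma_nF_n-\sum_{k=1}^n\gamma_{k-1}\Delta F_k-\sum_{k=1}^n\eps_k\Delta\beta_k\Delta F_k.
\]
The first term is handled by H\"older's inequality. The second is a sum of martingale differences, so that new random signs may be inserted. In both sums the $\mathcal R$-boundedness of the unit ball of $Y$ then lets us pull out $\sup_k|\gamma_k|_Y$ pointwise. H\"older's inequality and the UMD property of $X$ finish the proof.
\end{proof}

\section{Cutting a cube}\label{cutting}

\begin{lem}\label{cut}
Let $Q$ be a cube, $\phi\in L^p(\mu)$ and $0<\eta<1/2$.
\begin{itemize}
\item[(a)] If $\sigma\ge0$, there is a set $I\subset(0,1)$ with $|I|\ge1-\eta$ such that
\[
J(x)=\int_I\int_Q|1_{tQ}(x)-1_{tQ}(y)|\frac{|\phi(y)|}{|x-y|^d}\,d\mu(y)\,dt
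\]
satisfies $\|1_QJ\|_{q'}\le C_\eta\ell(Q)^{-d\sigma}\|1_Q\phi\|_p$.
\item[(b)] If $m:=\int_Q(1+|\phi|^p+|\psi|^q)\,d\mu\le\Lambda\ell(Q)^d$, then every subinterval of $(0,1)$ of length $2\eta$ contains a number $t$ such that
\[
\iint_{Q\times Q}|1_{tQ}(x)-1_{tQ}(y)|\frac{|\psi(x)\phi(y)|}{|x-y|^d}\,d\mu(y)\,d\mu(x)\le C_{\eta,\Lambda}\,m.
\]
\end{itemize}
\end{lem}

\begin{proof}
(a) By scaling, assume that $Q=B(0,1)$, $\phi=1_Q\phi$ and $\|\phi\|_p=1$. Let $I$ be the set of $t$ such that
\[
\int_{||y|-t|\le r}|\phi|^p\,d\mu\le Cr/\eta\qquad\text{for all }r>0.
\]
Then $|I|\ge1-\eta$ by the maximal inequality on the line.

Consider the points $y$ with $r/2<|x-y|\le r$. If $tQ$ separates such a point from $x$, then $|t-|x||\le r$. If some $t\in I$ has this property, then $\int_{B(x,r)}|\phi|^p\,d\mu\le C_\eta r$, and H\"older's inequality gives $r^{-d}\int_{B(x,r)}|\phi|\,d\mu\le C_\eta r^{-(d-1)/p}$. Hence
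\[
J(x)\le C_\eta\sum_{r=2^{-j}\le2}r\min\{M\phi(x),r^{-(d-1)/p}\}.
\]
We sum this as in Hedberg's argument \cite{Hed} and its Morrey space version \cite{Adams}. Let $\kappa=p/q'=1-p\sigma\in(0,1]$. The minimum is at most $(M\phi)^\kappa r^{-(d-1)\sigma}$, so that $J\le C_\eta(M\phi)^\kappa$ if $(d-1)\sigma<1$. If $(d-1)\sigma=1$, then $(d-1)/p=1/(1-\kappa)>1$. Splitting at $r=(M\phi)^{\kappa-1}$ gives two geometric series and the same bound. Finally, $\|(M\phi)^\kappa\|_{q'}=\|M\phi\|_p^\kappa\lesssim1$.

(b) If $\sigma<0$, replace $q$ by $p'<q$. Then $\int_QJ|\psi|\,d\mu\le C_\eta\ell(Q)^{-d\sigma}m^{1+\sigma}$ by (a), and the given interval meets $I$ in measure at least $\eta$.
\end{proof}

\begin{rem}\label{dyadic}
For Lebesgue measure and a bounded scalar kernel, it suffices in Theorem \ref{main} to test dyadic cubes. Given $Q$, take a dyadic $P\subset Q$ of comparable size, and let $b=b^1_P$. Fix $\eta$, depending only on the parameters, with $\int_{P\setminus(1-3\eta)P}|b|\le|P|/2$. Apply (a) to $P$ and $b$, with $q$ replaced by $p'$ if $\sigma<0$. Let $\psi$ be the average of $1_{tP}$ over $t\in I\cap(1-3\eta,1-\eta)$. Then $|T(\psi b)|\le|Tb|+J/\eta$ on $P$, and $|T(\psi b)|\lesssim1$ off $P$. Thus a multiple of $\psi b$ serves as $b^1_Q$, and $b^2_Q$ is found in the same way.
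\end{rem}

\subsection*{The big pieces}
Let $Q$ be regular, and put
\[
w^1_Q=1_Q\big(|b^1_Q|^p+|Tb^1_Q|_Y^{q'}\big),\qquad w^2_Q=1_Q\big(|b^2_Q|^q+|T^*b^2_Q|_Z^{p'}\big).
\]
For $0<\tau\le1/(2D)$, let $H^i_\omega(Q)$ be the set of $x\in Q$ such that
\[
\operatorname{Re}\int_Pb^i_Q\,d\mu\ge\tau\mu(P)\quad\text{whenever }x\in P\in\D(\omega),\ \ell(P)\le\ell(Q).
\]
The maximal cubes that meet $Q$ and violate this inequality are disjoint and lie in $3Q$. Hence $\operatorname{Re}\int_{H^i_\omega(Q)}b^i_Q\,d\mu\ge\mu(Q)/2$, and $\mu(H^i_\omega(Q))\gtrsim\mu(Q)$ by H\"older's inequality, uniformly in $\omega$ and $\tau$. Averaging over the dyadic systems as in \cite{NTVvit}, we define
\[
G^i(Q)=\big\{x\in(1-\tau)Q:\ Mw^i_Q(x)\le1/\tau,\ \Prob(x\in H^i_\omega(Q))\ge\tau\big\},
\]
less the null set of Lemma \ref{regular}. The first two conditions exclude a set of measure $O(\tau)\mu(Q)$. We can therefore fix $\tau$ so small that
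\begin{equation}\label{big}
\mu(G^i(Q))\ge\tau\mu(Q).
\end{equation}

The following Cotlar-type estimate adapts those of \cite{HN,MMT}, with Lemma \ref{cut} in place of a buffer.

\begin{lem}\label{cotlar}
For all $r>0$ we have $T_rb^1_Q(x)\in C\cT$ if $x\in G^1(Q)$, and $(T^*)_rb^2_Q(x)\in C\cT^*$ if $x\in G^2(Q)$.
\end{lem}

\begin{proof}
By symmetry we consider $b=b^1_Q$ only. For $r\ge\tau\ell(Q)/2$ the size condition suffices. Otherwise Lemma \ref{regular} lets us assume that $P=B(x,r)\subset Q$ is regular. Put $b'=b^2_P$, and note that $\int_P(w^1_Q+w^2_P)\,d\mu\lesssim\mu(P)$. Choose $t\in(1-3\eta,1-\eta)$ by Lemma \ref{cut}(b) for $P,b,b'$, with a constant $\eta$ so small that $|\int_{tP}b'\,d\mu|\ge\mu(P)/2$. As operators on $X$,
\begin{align*}
\int_{tP}b'\,T(1_{P^c}b)\,d\mu={}&\int_{tP}b'\,Tb\,d\mu-\Big(\int_{tP}b\,T^*b'\,d\mu\Big)^*\\
&-\int_{tP}b'\,T(1_{P\setminus tP}b)\,d\mu+\int_{P\setminus tP}b'\,T(1_{tP}b)\,d\mu.
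\end{align*}
All four terms on the right lie in $C\mu(P)\cT$: the first two by H\"older's inequality, and the others by the choice of $t$. On $tP$, the function $T(1_{P^c}b)$ differs from $T_rb(x)$ by an element of $C\,Mb(x)\cT$, by \eqref{kernel}. Divide by $\int_{tP}b'\,d\mu$.
\end{proof}

\section{The operator between two big pieces}\label{core}

This section is devoted to the following estimate.

\begin{prop}\label{pieces}
Let $R\subset Q$ be regular cubes, $|f|_X\le1_{R\cap G^1(Q)}$ and $|g|_{X^*}\le1_{G^2(R)}$. For every $\eps>0$,
\[
|\langle Tf,g\rangle|\le(C_\eps+\eps\Theta)\mu(R).
\]
\end{prop}

\subsection*{A change of measure}
We may assume that there is a point $x_0\in R\cap G^1(Q)$. Write
\[
b_1=b^1_Q,\qquad b_2=b^2_R,\qquad w=1+w^1_Q+w^2_R,\qquad d\nu=w\,d\mu.
\]
Since $R\subset B(x_0,\ell(R))\subset3R$, we have $\nu(R)\lesssim\mu(R)$. By Young's inequality, the functions
\[
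B_i=1_Rb_i/w,\qquad\beta=1_Rb_2(Tb_1)/w,\qquad\beta'=1_Rb_1(T^*b_2)/w
\]
are bounded by $1$, the last two in $Y$ and $Z$ respectively.

Let $\eta>0$ be small. Choose a compact set $G\subset(1-\eta)R$ on which $M(1_Rw)\le1/\eta$, with $\mu(R\setminus G)\lesssim\eta\mu(R)$. Then
\begin{equation}\label{growth}
\nu(B(x,r))\le C_\eta r^d\qquad(x\in G,\ r>0).
\end{equation}
For $r\le\eta\ell(R)/2$ this is immediate. For larger $r$, use $B(x,r)\subset B(x_0,3r/\eta)$ and $Mw^1_Q(x_0)\le1/\tau$. After a dyadic rescaling we may assume that $20\le\eta\ell(R)<40$, so that $\dist(G,R^c)\ge10$.

\subsection*{Collapsing the complement of $G$}
Let $\delta(x)=\dist(x,G)$. Cover $G^c$ by Whitney cubes $W_1,W_2,\dots$ such that $10\ell(W_i)\le\dist(W_i,G)\lesssim\ell(W_i)$ and the $4W_i$ have bounded overlap. By \eqref{growth}, Lemma \ref{cut}(b) applies to $4W_i$, $b_1$ and $b_2$. It gives a cube $V_i$ with $W_i\subset V_i\subset2W_i$, across whose boundary the interaction within $4W_i$ is at most $C_\eta\nu(4W_i)$.

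Put $\Phi(x)=x$ on $G$. For $x\notin G$, let $\Phi(x)$ be the centre of the first $V_i$ that contains $x$. Thus
\[
|\Phi(x)-x|\le\delta(x)/9,\qquad\Phi^{-1}(G)=G.
\]
Call a pair $(x,y)$ \emph{close} if $|x-y|\le c\max\{\delta(x),\delta(y)\}$, with a small $c=c(N)$, and \emph{distant} otherwise. If a close pair has $\Phi(x)\ne\Phi(y)$, then some $V_i$ contains exactly one of its points, and $4W_i$ contains both. If also $\delta(x)\le3$, then $4W_i\subset R$. Hence
\begin{equation}\label{close}
\iint_{\text{close},\ \Phi(x)\ne\Phi(y),\ \delta(x)\le3}\frac{|b_2(x)b_1(y)|}{|x-y|^d}\,d\mu\,d\mu\le C_\eta\nu(R).
\end{equation}
Let $\Gamma_j$ be the set of distant pairs with $2^{-j-1}<|x-y|\le2^{-j}$. On $\Gamma_j$ we have $\delta(x)+\delta(y)+|\Phi(x)-\Phi(y)|\lesssim2^{-j}$. By \eqref{growth},
\begin{equation}\label{marginal}
\text{both marginals of }2^{jd}1_{\Gamma_j}\,\nu\otimes\nu\text{ are at most }C_\eta\nu.
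\end{equation}

\subsection*{Adapted martingales}
Let $\D=\D(\omega)$ and $\D'=\D(\omega')$ be independent. Let $E_k$ be the conditional expectation, with respect to $\nu$, on the \emph{cells} $\Phi^{-1}P$ with $P\in\D_k$, and define $E'_k$ likewise. Cells of measure zero are ignored. If $k\ge0$ and $P\in\D_k$ meets $G$, then $\Phi^{-1}P\subset2P\subset R$, and $\delta\le\frac98\,2^{-k}$ on $\Phi^{-1}P$.

Consider the measures
\[
\varsigma_0=1_{R\setminus G}|b_1|\mu,\qquad\varsigma=\tfrac4\tau(\varsigma_0+\Phi_\#\varsigma_0)+\eta\,\Phi_\#(1_R\nu).
\]
The total mass of $\varsigma$ is $O(\eta^{1/p'})\mu(R)$, with a constant independent of $\eta$. Let $H_\omega$ be what remains of $H^1_\omega(Q)\cap G$ after removing all $P\in\D$ with $\varsigma(P)>\mu(P)$. The removed cubes cover a set of $\mu$-measure at most $\|\varsigma\|$. If $k\ge0$ and $P\in\D_k$ meets $H_\omega$, then
\begin{equation}\label{accr}
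\Big|\int_{\Phi^{-1}P}b_1\,d\mu\Big|\ge\tfrac34\tau\mu(P)\ge\tfrac34\tau\eta\,\nu(\Phi^{-1}P),
\end{equation}
because $P$ and $\Phi^{-1}P$ have the same intersection with $G$. Put
\[
f_\omega(x)=\frac{1_{H_\omega}(x)f(x)}{\Prob(x\in H^1_\omega(Q))},
\]
and define $g_{\omega'}$ in the same way from $b_2$, $\D'$ and $H^2_{\omega'}(R)$. Then $|f_\omega|\le1/\tau$, $|f-\E f_\omega|\le1$ and $\|f-\E f_\omega\|_{L^1(\mu)}\lesssim\eta^{1/p'}\mu(R)$, and similarly for $g$. We can thus fix $\eta$, depending on $\eps$ but not on $\Theta$, so that
\begin{equation}\label{discard}
|\langle Tf,g\rangle-\E\langle Tf_\omega,g_{\omega'}\rangle|\le\eps\Theta\mu(R).
\end{equation}
In the rest of this section, constants may depend on $\eta$.

Let $F=f_\omega/w$. For $k\ge0$, let $\lambda_k=1/E_kB_1$ on the cells that meet $H_\omega$, and $\lambda_k=0$ elsewhere. Put
\[
h_k=\lambda_kF_k\quad(k\ge0),\qquad h_{-1}=F_{-1}=0.
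\]
Define $\lambda'_k$ and $u_k$ correspondingly from $B_2$, $g_{\omega'}$ and $E'_k$. By \eqref{accr}, all these functions are uniformly bounded. They vanish outside $R$. Since $h_kE_kB_1=F_k$, the function $b_1\Delta h_k$ has $\mu$-integral zero on each cell of generation $k-1\ge0$. The same identity and martingale convergence give $b_1h_k\to f_\omega$ a.e.\ on $G$, while $h_k$ eventually vanishes at each point off $G$. For $k\ge1$,
\[
\Delta h_k=\lambda_k\Delta F_k-\lambda_k\lambda_{k-1}(E_kB_1-E_{k-1}B_1)F_{k-1}-1_{\{\lambda_k=0\}}h_{k-1}.
\]
The last terms have disjoint supports for different $k$. Lemma \ref{para} therefore gives, for all $\omega$ and $\omega'$,
\begin{equation}\label{square}
[\Delta F_k]+[\Delta h_k]+[\Delta u_k]\lesssim\nu(R)^{1/2}.
\end{equation}

\subsection*{Decomposition of the operator}
Write $\mathcal B(h,u)=\langle T(b_1h),b_2u\rangle$. The qualitative boundedness of $T$, $b_1$ and $b_2$ shows that $\E\langle Tf_\omega,g_{\omega'}\rangle$ is the limit, as $\bar k\to\infty$, of the expectation of
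\begin{equation}\label{tele}
\mathcal B(h_{\bar k},u_{\bar k})=\sum_{k=1}^{\bar k}\mathcal B(h_k,\Delta u_k)+\sum_{k=1}^{\bar k}\mathcal B(\Delta h_k,u_{k-1})+\mathcal B(h_0,u_0).
\end{equation}
We bound this expectation by $C\nu(R)$, starting with the first sum. Splitting into cells gives
\begin{equation}\label{ident}
\begin{split}
&\mathcal B(h_k,\Delta u_k)=\int\langle\beta h_k,\Delta u_k\rangle\,d\nu\\
&\quad+\iint b_2(x)b_1(y)\big\langle K(x,y)(h_k(y)-h_k(x)),\Delta u_k(x)\big\rangle\,d\mu\,d\mu.
\end{split}
\end{equation}
The double integral converges absolutely almost surely, by \eqref{close}, \eqref{marginal} and
\begin{equation}\label{lip}
\E|h_k(y)-h_k(x)|\lesssim\min\{1,2^k|\Phi(x)-\Phi(y)|\}.
\end{equation}

The function $\Delta u_k$ lives on cells $\Phi^{-1}P$ such that $P\in\D'_{k-1}$ meets $G$. If $3P$ meets $G^1(Q)$, pick $x_P$ in the intersection and put $c_k=T_{10\ell(P)}b_1(x_P)$ on $\Phi^{-1}P$. Otherwise $h_k=0$ on $\Phi^{-1}P$, and we pick any $x_P\in P$ and put $c_k=0$. By Lemma \ref{cotlar}, $c_k\in C\cT$. For $x\in\Phi^{-1}P$, let
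\[
K_k(x,y)=K(x,y)-K(x_P,y)1_{\{|y-x_P|>10\ell(P)\}},
\]
so that
\begin{equation}\label{decay}
K_k(x,y)\in C|x-y|^{-d}(1+2^k|x-y|)^{-\alpha}\,\cT.
\end{equation}
By the cancellation of $b_2\Delta u_k$, the first sum in \eqref{tele} equals $\Sigma_1+\Sigma_2$, where
\begin{align*}
\Sigma_1&=\sum_k\int\langle(\beta-B_2c_k)h_k,\Delta u_k\rangle\,d\nu,\\
\Sigma_2&=\sum_k\iint b_2(x)b_1(y)\big\langle K_k(x,y)(h_k(y)-h_k(x)),\Delta u_k(x)\big\rangle\,d\mu\,d\mu.
\end{align*}

\subsection*{The paraproduct $\Sigma_1$}
Abbreviate $E'=E'_{k-1}$ and write
\[
h_k=(I-E')h_k+E'\big(\lambda_k(I-E')F_k\big)-(E'\lambda_k)E'(F-F_k)+(E'\lambda_k)E'F.
\]
Note that $\beta-B_2c_k$ takes values in $C\cT$.

In the first two terms, expand $h_k=\sum_{n=0}^k\Delta h_{k-n}$ and $F_k=\sum_{n=0}^k\Delta F_{k-n}$, and fix $n$. The resulting functions vanish at $x$ if the cube of $\D'_{k-1}$ containing $\Phi(x)$ lies in a single cube of $\D_{k-n}$. Let $\chi_k(x)$ be the indicator of the opposite event, whose probability in $\omega$ is $O(2^{-n})$. By Stein's inequality and \eqref{square}, the contribution to $\Sigma_1$ is at most $C\nu(R)^{1/2}[\chi_k\Delta u_k]$. Since $u_k$ does not depend on $\omega$, \eqref{cotype} bounds its expectation by $C2^{-\theta n}\nu(R)$, which is summable in $n$.

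In the third term, $F-F_k=\sum_{n\ge1}\Delta F_{k+n}$. We have $E'\Delta F_{k+n}=E'(\chi_k\Delta F_{k+n})$, where now $\chi_k(x)$ indicates that the cube of $\D_{k+n-1}$ containing $\Phi(x)$ does not lie in a single cube of $\D'_{k-1}$. This has probability $O(2^{-n})$ in $\omega'$, on which $F$ does not depend. We conclude as before.

The last term $v_k=(E'\lambda_k)E'F$ is constant on the cells of $E'_{k-1}$. By the cancellation of $b_2\Delta u_k$, we may replace its coefficient $\beta-B_2c_k$ by $E'_k\beta-\lambda'_{k-1}(E'_kB_2)E'_{k-1}\beta$. On the support of $\Delta u_k$ this equals
\[
(E'_k\beta-E'_{k-1}\beta)-\lambda'_{k-1}(E'_{k-1}\beta)(E'_kB_2-E'_{k-1}B_2).
\]
After removing the factors with values in $C\cT$, Lemma \ref{para} applies to both parts, and the contribution is $O(\nu(R))$. Thus $\E|\Sigma_1|\lesssim\nu(R)$.

\subsection*{The double integral $\Sigma_2$}
If $\Delta u_k(x)\ne0$, then $2^k\delta(x)\le3$. For a close pair we have $|\Phi(x)-\Phi(y)|\lesssim\delta(x)$. Summing \eqref{lip} over these $k$ gives at most $C1_{\{\Phi(x)\ne\Phi(y)\}}$. By \eqref{close}, the close pairs contribute $O(\nu(R))$ in expectation.

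For the distant pairs, expand $h_k=\sum_{i=0}^k\Delta h_i$ and split into the sets $\Gamma_j$, $j\in\Z$. Only pairs whose images under $\Phi$ are separated by $\D_i$ contribute. Split these further according to the largest $m\in\Z$ such that $\Phi(x)$ and $\Phi(y)$ share a cube of $\D_m$ and a cube of $\D'_m$. This $m$ exists almost surely, and $m<i$. Fix
\[
n=k-m\ge1,\qquad l=j-m\in\Z,\qquad k-i\in\{0,\dots,n-1\},
\]
so that $k$ is the only remaining index.

Consider first the pairs separated by $\D_{m+1}$. Let $\chi_k(x)$ indicate that the cube of $\D'_{\max\{j,k\}}$ containing $\Phi(x)$ is within $C2^{-j}$ of a face of a cube of $\D_{m+1}$. On our pairs $\chi_k(x)=1$, so that we may replace $\Delta u_k$ by $\chi_k\Delta u_k$. The probability in $\omega$ that $\chi_k(x)=1$ is $O(2^{-l_+})$.

Divide the indices $k$ into residue classes modulo $\max\{n,l\}$. To each class apply Lemma \ref{couple}, with the partitions into the sets $\Phi^{-1}(P\cap P')$, where $P\in\D_m$ and $P'\in\D'_m$. Its hypotheses hold by \eqref{marginal} and \eqref{decay}, and we obtain the bound
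\[
C\max\{n,l\}\,2^{-\alpha(n-l)_+}[\Delta h_i][\chi_k\Delta u_k].
\]
By \eqref{cotype} and \eqref{square}, its expectation is at most
\begin{equation}\label{summand}
C\max\{n,l\}\,2^{-\alpha(n-l)_+-\theta l_+}\,\nu(R).
\end{equation}
The other pairs are separated by $\D'_{m+1}$. Define $\chi_k$ with $\D$ and $\D'$ interchanged. It equals $1$ at both $x$ and $y$, so that we may replace $\Delta h_i$ by $\chi_k\Delta h_i$, and we get \eqref{summand} again. Finally, $n$ times \eqref{summand} is summable over $n\ge1$ and $l\in\Z$. Thus $\E|\Sigma_2|\lesssim\nu(R)$.

\subsection*{Conclusion}
The second sum in \eqref{tele} is estimated in the same way with the two sides interchanged, using $T^*$, $\beta'$ and $G^2(R)$. The index $k-1$ in place of $k$ only shifts the ranges of $n$ and $i$ by one. For $\mathcal B(h_0,u_0)$ we also use the interchanged form of \eqref{ident}. Its single integral is trivially $O(\nu(R))$. In its double integral both variables lie in $R$, and $\ell(R)\lesssim1$. Hence the kernel itself satisfies \eqref{decay} with $k=0$, and the estimate of $\Sigma_2$ applies. Together with \eqref{discard} and $\nu(R)\lesssim\mu(R)$, this proves Proposition \ref{pieces}.\qed

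\section{Synthesis}\label{synthesis}

The following lemma of John--Str\"omberg type takes the place of the good-$\lambda$ method used in \cite{MMV,MMT}. It removes the restriction to a big piece on one side of the pairing at a time.

\begin{lem}\label{count}
Let $Q$ be a cube, $|f|\le1_Q$, $L\ge1$ and $i\in\{1,2\}$. Suppose that $\int_{G^i(R)}|T(1_Rf)|\,d\mu\le L\mu(R)$ for all regular $R\subset Q$. Then, for $S\subset Q$ and $\lambda\ge0$,
\[
\int_S|Tf|\,d\mu\le\lambda\mu(S)+CL\,\mu(Q\cap\{|Tf|\ge\lambda\})+CL\int_S\log\frac{\ell(Q)}{\dist(x,\partial Q)}\,d\mu.
\]
The same holds for $T^*$.
\end{lem}

\begin{proof}
Let $R=B(x,r)\subset Q$ be regular. On $(1-\tau)R$ we have $|T(1_{R^c}f)-T_rf(x)|\lesssim1$. By \eqref{big} and Chebyshev's inequality,
\begin{equation}\label{level}
\mu\{y\in R:|Tf(y)-T_rf(x)|\le L'\}\ge\tfrac12\tau\mu(R),
\end{equation}
where $L'=CL$ with a large $C$. For $j\ge2$, put
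\[
S_j=\big\{y\in Q:\big||Tf(y)|-\lambda-jL'\big|\le2L'\big\},
\]
and let $n(x)$ be the number of $j\ge2$ with $M1_{S_j}(x)\ge\tau/2$. The sets $S_j$ have overlap at most $5$, so that
\[
\int n\,d\mu\lesssim\sum_j\mu(S_j)\le5\mu(Q\cap\{|Tf|\ge\lambda\}).
\]

Let $x$ be an interior point of $Q$ which is a Lebesgue point of $Tf$ and satisfies Lemma \ref{regular}. By \eqref{level}, $|T_rf(x)|\ge|Tf(x)|-2L'$ for all small regular $B(x,r)$. At $r_0=\dist(x,\partial Q)$ we have $|T_{r_0}f(x)|\lesssim\log(\ell(Q)/r_0)$. Halving $r$ changes $T_rf(x)$ by $O(1)$, and so does the passage to a regular cube in Lemma \ref{regular}. Hence each number $\lambda+jL'$ between $|T_{r_0}f(x)|$ and $|Tf(x)|-2L'$ is within $L'$ of $|T_rf(x)|$ for some regular $B(x,r)\subset Q$. By \eqref{level}, each such $j\ge2$ is counted in $n(x)$. Therefore
\[
|Tf(x)|\le\lambda+|T_{r_0}f(x)|+(n(x)+6)L',
\]
and it remains to integrate over $S$.
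\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $0<\eps<1$ and $L=C_\eps+\eps\Theta$. Let $Q$ be regular and $|f|\le1_{G^1(Q)}$. By Proposition \ref{pieces} and duality, Lemma \ref{count} applies with $i=2$. The logarithm has a bounded average on a regular cube, so that $S=Q$ and $\lambda=0$ give $\int_Q|Tf|\,d\mu\lesssim L\mu(Q)$. By duality again,
\[
\int_{G^1(Q)}|T^*(1_Qg)|\,d\mu\lesssim L\mu(Q)
\]
for all regular $Q$ and \emph{all} $g$ with $|g|\le1$.

Now let $S$ be a bounded set and $|g|\le1_S$. Apply Lemma \ref{count} to $T^*$, with $i=1$, a cube $Q$ such that $S\subset\frac12Q$, and $\lambda=\eps^{1/3}\Theta$. Since $\mu\{|T^*g|\ge\lambda\}\le\eps^{-2/3}\mu(S)$, we obtain
\begin{equation}\label{restricted}
\int_S|T^*g|\,d\mu\le\Theta_0\mu(S),\qquad\Theta_0=C'_\eps+C\eps^{1/3}\Theta,
\end{equation}
where $C$ does not depend on $\eps$.

Finally, let $f,g$ be bounded and boundedly supported, with unit $L^2$ norms. Cutting at the levels of the decreasing rearrangement, write $f=\sum_{k\in\Z}a_k2^{-k/2}f_k$, where $|f_k|\le1$, $\mu\{f_k\ne0\}\le2^k$ and $\sum a_k^2\lesssim1$. Do the same for $g$. By \eqref{restricted}, and by \eqref{extrap} with $s=4$ or $s=4/3$,
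\[
2^{-(k+l)/2}|\langle Tf_k,g_l\rangle|\lesssim\min\{2^{|k-l|/2}\Theta_0,\ 2^{-|k-l|/4}\Theta\}.
\]
Schur's test gives $\Theta\le C(1+2^{n/2}\Theta_0+2^{-n/4}\Theta)$ for every $n\ge1$. Choose $n$ large and then $\eps$ small. As $\Theta$ is finite, it can be absorbed, so that $\Theta\lesssim1$. The theorem follows from \eqref{extrap}.
\end{proof}

\section{Martingale models with large norm}\label{models}

We turn to Theorem \ref{counter}. From now on all functions are real-valued and $\sigma>0$. We first construct large operators whose testing functions have images controlled in $L^p$ and $L^q$ only. In Section \ref{sharp}, a bounded perturbation will improve these images inside their cubes.

\subsection*{Models}
On $\T^n=(\R/\Z)^n$, let $E_k$ integrate out $t_{k+1},\dots,t_n$. A \emph{model} is an operator
\[
S=\sum_{k=1}^nm_kE_{k-1},\qquad m_k=m_k(t_1,\dots,t_k)\in C^\infty,\qquad|m_k|+|\partial_km_k|\le1.
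\]
Its \emph{sections} are the models $S^t=\sum_{j>k}m_j(t,\cdot)E_{j-1}$ in the remaining variables, where $0\le k\le n$ and $t\in\T^k$. We define a norm on $\R^2$ by
\[
\cC_S(f,c)=\inf\big\{(\|b\|_p^p+\|c+Sb\|_p^p)^{1/p}:E_0b=f\big\}.
\]
Throughout this section, \emph{every condition or assertion on $\cC_S$ includes its counterpart with $(S^*,q)$ in place of $(S,p)$}. A model is \emph{$B$-admissible} if $\cC_{S^t}(1,0)\le B$ for all its sections. Multiplying a model by a number in $[0,1]$ preserves this property. We use three operations.

\emph{Concatenation.} In `$S$ followed by $H$', the variables and terms of $H$ are placed after those of $S$. Testing with $b\otimes b'+(c+Sb)\otimes b''$, where $b',b''$ are nearly extremal for $\cC_H(1,0)$ and $\cC_H(0,1)$, we see that the new model satisfies
\begin{equation}\label{concat}
\cC(f,c)\le\cC_H(1,0)\|b\|_p+\cC_H(0,1)\|c+Sb\|_p\qquad\text{if }E_0b=f.
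\end{equation}

\emph{Shear.} A shear by $a\in\R$ is the self-adjoint model $(a/L)\sum_{k=1}^LE_{k-1}$, where $L\ge|a|$. We apply it only to functions independent of its variables, on which it acts as multiplication by $a$. Thus a shear by $a$ followed by $H$ has $\cC(f,c)\le\cC_H(f,c+af)$.

\emph{Branching.} Take a new variable $t$, with zero coefficient. Follow it by $H_+$ on one half of $\T$ and by $H_-$ on the other, padding with zero terms to make their lengths equal. Then
\begin{equation}\label{branch}
\cC(f,c)^p\le\tfrac12\cC_{H_+}(f+g,c)^p+\tfrac12\cC_{H_-}(f-g,c)^p\qquad(g\in\R).
\end{equation}
To make the coefficients smooth, multiply them by a smooth $\vartheta(t)\in[0,1]$ that vanishes near the two discontinuities and equals $1$ off a small set. This preserves the admissibility of the later sections. For finitely many given triples $(f,c,g)$, it changes \eqref{branch} by an arbitrarily small amount. We use finitely many branchings and triples, and our constants leave room for these errors, so we omit them from the notation.

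\subsection*{Two constructions}
The first lemma makes $\cC(1,0)$ small, at the expense of $\cC(0,1)$.

\begin{lem}\label{dilute}
Let $\rho\ge1$, $W=2^J\ge1$ and $B\ge C_1\rho$, with a suitable $C_1=C_1(p,q)$. Suppose that $G$ is $B$-admissible and
\begin{equation}\label{wide}
\cC_G(f,c)\le\rho(|f|+|c|/W).
\end{equation}
Then there is a $B$-admissible $H$ with $\cC_H(1,0)\le2$ and $\cC_H(0,W)\le C(\rho)$, where $C(\rho)$ depends only on $\rho,p,q$.
\end{lem}

\begin{proof}
We define models $H_{j,n}$ for $j\le J$ and $n\ge0$. Let $H_{j,n}=0$ if $j\le0$. For $j\ge1$, let $H_{j,n}=G$ if $j=J$ or $n=0$. In the other cases, $H_{j,n}$ consists of a shear by $-2^j$ and a branching. Each branch carries a shear by $2^j$, followed by $H_{j+1,n-1}$ on one branch and by $H_{j-2,n-1}$ on the other. The corresponding norms satisfy
\begin{equation}\label{recur}
\cC_{j,n}(f,c)^p\le\tfrac12\cC_{j+1,n-1}(f+g,c+2^jg)^p+\tfrac12\cC_{j-2,n-1}(f-g,c-2^jg)^p.
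\end{equation}

Taking $(f,c,g)=(1,0,0)$ gives $\cC_{j,n}(1,0)^p\le1-\kappa+\kappa\rho^p\le\rho^p$. Here $\kappa$ is the probability that the walk from $j$ with steps $+1$ and $-2$ ends in a copy of $G$. Each step multiplies the expectation of $(3/2)^j$ by $35/36$, whence
\[
\kappa\le(3/2)^{j-J}+(35/36)^n(3/2)^j.
\]

Let $x_{j,n}=\cC_{j,n}(0,2^j)$. Taking $(f,c,g)=(0,2^j,1)$ in \eqref{recur} and using Minkowski's inequality gives $x_{j,n}\le\rho+2^{-1/p}x_{j+1,n-1}$. In the terminal cases $x_{j,n}\le\rho$. Hence $x_{j,n}\lesssim\rho$ for all $j$ and $n$.

Consider a section that starts within the shears or the branching at the head of $H_{j,n}$. With $g=0$, it carries $(1,0)$ to some $(1,a)$ with $|a|\le2^j$, at the start of $H_{j+1,n-1}$ or $H_{j-2,n-1}$. So its value $\cC(1,0)$ is $O(\rho)$. By induction on $n$, all $H_{j,n}$ are $B$-admissible.

Take $H=H_{J-j_0,n}$, with $j_0=j_0(\rho)$ and then $n$ so large that $\kappa\rho^{\max\{p,q\}}\le1/2$. Then $\cC_H(1,0)\le3/2$ and $\cC_H(0,W)\lesssim2^{j_0}\rho$.
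\end{proof}

The second lemma is where $\sigma>0$ is needed. It is essential that $\rho_0$ does not depend on $\eps$.

\begin{lem}\label{kill}
There is $\rho_0=\rho_0(p,q)$ such that, for every $\eps>0$ and every integer $W\ge1$, some model $S$ has the following properties, together with their counterparts for $(S^*,q)$.
\begin{itemize}
\item[(a)] All sections satisfy $\|S^t1\|_p\le C_\eps W$.
\item[(b)] For each $(f,c)$ there is $b$ with $E_0b=f$ and
\[
\|b\|_p\le\rho_0(|f|+|c|),\qquad\|Wc+Sb\|_p\le\eps W(|f|+|c|).
\]
\end{itemize}
\end{lem}

\begin{proof}
We describe $S/W$. The first $k$ terms of $Sb$, and of $S^*b$, depend only on $E_kb$. We may therefore prescribe $b$ step by step as a martingale. Along the way, $f$ denotes its current value, and $c$ denotes the initial $c$ plus the terms of $Sb/W$ (or $S^*b/W$) met so far. Let $s=1/q-1/p$, and let $\delta=\delta(p,q)>0$ be small. The model consists of $n$ identical stages, each with two steps.

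\emph{Step 1.} Take $W^2$ new variables, put $\xi_i=\sqrt2\cos2\pi t_i$, and use the operator $s\delta\Pi$, where $\Pi=W^{-1}\sum_i\xi_iE_{i-1}$. The corresponding coefficients $s\delta\xi_i$ of $S$ are allowed when $\delta$ is small. Put
\[
u=\Pi1=W^{-1}\sum_i\xi_i,\qquad v=\Pi u=W^{-2}\sum_{j<i}\xi_i\xi_j.
\]
All moments of $u$ and $v$ are bounded independently of $W$. Moreover, $\E u=\E v=\E uv=0$, $\E u^2=1$, $\Pi^*1=0$ and $\Pi^*u=1$. We let $f_1=f+cu$, which gives
\[
c_1=c+s\delta(fu+cv)\quad\text{for }S,\qquad c_1=c+s\delta c\quad\text{for }S^*.
\]
Thus the pair $(f_1-uc_1,c_1)$ is $(f,c)$ plus $\delta$ times a random linear function of $(f,c)$ with bounded moments. Its mean is $((1-s\delta)f,c)$ for $S$, and $(f,(1+s\delta)c)$ for $S^*$.

\emph{Step 2.} Take one new variable and two disjoint arcs of length $\delta/2$. Put
\[
l_1=2(2+u+u^2)/\delta,\qquad l_2=-2(1+u^2)/\delta.
\]
On the $i$th arc, let the martingale take the value $l_ic_1$, and apply a shear by the bounded amount $-1/l_i$. This makes $c=0$, and we stop: all later coefficients vanish there. Off the arcs, the martingale property forces the value
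\[
f_2=\frac{(f_1-uc_1)-c_1}{1-\delta}.
\]
There we apply a shear by $2$, which gives $c_2=c_1+2f_2$, and pass to the next stage.

Conditionally on not stopping, $(f_2,c_2)=U(f,c)$ for a random matrix $U$ with
\[
U=\begin{pmatrix}1&-1\\2&-1\end{pmatrix}+O(\delta)
\]
in every $L^r$, $r<\infty$. The determinant of $\E U$ is $(1-s\delta)/(1-\delta)$ for $S$, and $(1+s\delta)/(1-\delta)$ for $S^*$. The displayed matrix has eigenvalues $\pm i$. Hence, for small $\delta$, the matrix $\E U$ is $(\det\E U)^{1/2}$ times an isometry of some Euclidean norm on $\R^2$, uniformly equivalent to the usual one. Expand $|Uz|^p$ in this norm around $(\E U)z$. The linear term has mean zero, so that for $S$
\[
(1-\delta)\E|Uz|^p\le\Big((1-\delta)\Big(\frac{1-s\delta}{1-\delta}\Big)^{p/2}+C\delta^2\Big)|z|^p=\big(1-\tfrac12p\sigma\delta+O(\delta^2)\big)|z|^p.
\]
For $S^*$ and $q$ we similarly get the factor $1-\frac12q\sigma\delta+O(\delta^2)$. Fix $\delta$ so that both factors are less than $1$, uniformly in $W$.

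By independence, the $L^p$ norm of the current pair, on the set where we have not stopped after $k$ stages, is at most $C\gamma^k(|f|+|c|)$, with $\gamma=\gamma(p,q)<1$. Summing over the stage at which we stop gives the bound for $\|b\|_p$, uniformly in $n$. Also, $c+Sb/W$ vanishes where we have stopped. So (b) holds, with room to spare, for some $n=n(\eps)$. The same applies to $S^*$.

We now replace the indicators of the arcs and of their complement, in the coefficients, by smooth approximations with values in $[0,1]$. As $b$ is linear in $(f,c)$, (b) survives if the approximations are close enough. For (a), each stage contributes to $S^t1$ and $(S^t)^*1$ only shears of size $O(W)$ and a bounded multiple of a partial sum of the $\xi_i$. These have all their $L^r$ norms $O(W)$.
\end{proof}

\begin{prop}\label{largemodel}
There are $\rho$ and $B$, depending only on $p,q$, such that for every $W=2^J\ge1$ some $B$-admissible model $G$ satisfies \eqref{wide}.
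\end{prop}

\begin{proof}
Put $\rho=2\rho_0+1$, $\eps=1/(2C(\rho))$ and $B=\max\{C_1\rho,\,2+2C(\rho)C_\eps\}$. For $W=1$ take $G=0$. Given $G$ for $W$, take $H$ from Lemma \ref{dilute}, and take $S$ from Lemma \ref{kill} with $2W$ in place of $W$. Let $G'$ be $S$ followed by $H$. By \eqref{concat},
\[
\cC_{G'}(f,2Wc)\le(2\rho_0+2C(\rho)\eps)(|f|+|c|)=\rho(|f|+|c|),
\]
which is \eqref{wide} for $2W$. For a section that starts within $S$, \eqref{concat} with $b=1$ gives $\cC(1,0)\le2+2C(\rho)C_\eps$. All other sections are sections of $H$.
\end{proof}

\section{Sharpness of the exponents}\label{sharp}

\subsection*{Transference to $\R^N$}
We pass from models to singular integrals by means of rapidly increasing frequencies, a device of Bourgain \cite{Bourgain}. By the \emph{kernel constant} we mean the supremum of the quantities in \eqref{kernel}, with $d=N$ and $\alpha=1$.

\begin{prop}\label{transfer}
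Let $N\ge1$ and $\sigma>0$. There are $C=C(N,p,q)$ and operators $T_0$ of arbitrarily large $L^2$ norm, with $C_c^\infty$ kernels of kernel constant at most $C$, such that every cube $Q$ supports bounded functions $b,b^*$ with $\int b=\int b^*=|Q|$ and
\[
\|b\|_p+\|T_0b\|_p\le C|Q|^{1/p},\qquad\|b^*\|_q+\|T_0^*b^*\|_q\le C|Q|^{1/q}.
\]
\end{prop}

\begin{proof}
Let $G=\sum_{j=1}^nm_jE_{j-1}$ be given by Proposition \ref{largemodel}, and put $G_{>k}=\sum_{j>k}m_jE_{j-1}$. A smooth, nearly extremal function for one section also serves the nearby sections. By a partition of unity on $\T^k$ and convexity, there are smooth $F_k$ on $\T^n$ such that, everywhere,
\[
E_kF_k=1,\qquad E_k\big(|F_k|^p+|G_{>k}F_k|^p\big)\le(2B)^p.
\]

Fix an even $\phi\in C_c^\infty(\R^N)$ with $\sum_{z\in\Z^N}\phi(\cdot-z)=1$, so that $\hat\phi(0)=1$ and $\hat\phi$ vanishes at the other integer points. Fix $\chi\in C^\infty_c(\R^N)$ with $1_{[0,1]^N}\le\chi\le1$. For large $\lambda$, put $\phi_j=\lambda^{jN}\phi(\lambda^j\cdot)$, $\iota(x)=(\lambda x_1,\dots,\lambda^nx_1)\in\T^n$, and
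\[
T_0f=\chi\sum_{j=1}^n(m_j\circ\iota)\,(\phi_j*f).
\]
Since $|\nabla(m_j\circ\iota)|\le2\lambda^j$ for large $\lambda$, the kernel constant is $O(1)$. For continuous $F$ on $\T^n$ we have, as $\lambda\to\infty$,
\[
\|\phi_j*(F\circ\iota)-(E_{j-1}F)\circ\iota\|_\infty\to0,\qquad\frac1{|Q|}\int_Q(F-E_kF)\circ\iota\to0,
\]
the latter uniformly over $\ell(Q)\ge\lambda^{-k-1/2}$. Both facts are checked directly on characters and extend by density.

Given $Q$, let $k$ be the least index in $\{0,\dots,n\}$ with $\ell(Q)\ge\lambda^{-k-1/2}$, or $k=n$ if there is none. Put $b=1_Q\,F_k\circ\iota$. Uniformly in $Q$, we have $\int b=(1+o(1))|Q|$ and $\|b\|_p\lesssim|Q|^{1/p}$. For $j<k$ we have $\lambda^j\ell(Q)<1$ and $\|\phi_j*b\|_p\lesssim(\lambda^j\ell(Q))^{N/p'}|Q|^{1/p}$, which sums to $O(|Q|^{1/p})$. The term $j=k$ is a single bounded operator. For $j>k$ we have $\lambda^j\ell(Q)\ge\lambda^{1/2}$, so that $1_Q$ and $\chi$ can be moved past the convolution, with an error $o(|Q|^{1/p})$ in $L^p$. Up to such an error, these terms add up to $\chi1_Q(G_{>k}F_k)\circ\iota$. This gives the bound for $T_0b$, and we normalize $b$. The adjoint is treated in the same way.

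By \eqref{wide} there is a smooth $F$ with $\|F\|_p\le2\rho$ and $\|W+GF\|_p\le2\rho$. The same computation with $k=0$ and $Q=[0,1]^N$ shows that the $L^p$ norm of $T_0$ is at least $W/(2\rho)-2$ for large $\lambda$. By \eqref{extrap}, the $L^2$ norm also tends to infinity with $W$.
\end{proof}

\begin{rem}
For $p=q<2$, Proposition \ref{transfer} contradicts Theorem 1.3 of the preprint \cite{LV}. The proof of Proposition 2.1 there uses the classical Cotlar inequality with a constant independent of $\|T\|$. That constant does depend on $\|T\|$, as is explained in \cite[Section 3]{HN}.
\end{rem}

The rest of this section proves Theorem \ref{counter}. Since $(N-1)(1/p+1/q)>N$, we can fix $r\in(1,\infty)$ such that
\begin{equation}\label{choice}
N\Big(\frac1p-\frac1r\Big)>\frac1p,\qquad N\Big(\frac1q-\frac1{r'}\Big)>\frac1q.
\end{equation}
Let $T_0$ be as in Proposition \ref{transfer}. We construct an operator $V$ with a $C^1_c$ kernel, whose kernel constant and $L^2$ norm are $O(1)$, such that $T_0+V$ has a $(p,q)$-accretive system with constant $O(1)$. Here and below, $O(\cdot)$ and $\lesssim$ are independent of $T_0$. A fixed multiple of $T_0+V$ then proves the theorem. The idea is to move the images under $T_0$ to a very fine scale, and then out of the cubes along thin tubes.

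\subsection*{Reduction to finitely many cubes}
For any such $V$, the function $1_Q$ serves as both testing functions when $Q$ is very small, very large or far from the origin, with thresholds depending only on $T_0$. To each remaining cube $Q$ we assign a dyadic $P\subset Q$ with $\ell(Q)<4\ell(P)$. These cubes $P$ form a finite family. Let $P^\circ=10^{-3}P$. The centres of distinct dyadic cubes are at distance at least half of the smaller side length. Hence
\begin{equation}\label{apart}
P\ne P',\quad\ell(P')\le\ell(P),\quad3P^\circ\cap3P'^\circ\ne\emptyset\quad\Longrightarrow\quad\ell(P')<\ell(P)/100.
\end{equation}

Take a compactly supported orthonormal $C^1$ wavelet basis \cite{Dau}. For a small dyadic $\eta$, let $\theta_i$, $i\in\eta\Z^N$, be its scaling functions of scale $\eta$. Let $\mathcal I_P$ be the set of $i$ for which the support of $\theta_i$ meets $2P^\circ$. Let $b_P=\sum b_{Pi}\theta_i$ and $b^*_P=\sum b^*_{Pi}\theta_i$ be the orthogonal projections of the functions that Proposition \ref{transfer} assigns to $P^\circ$. Put
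\[
h_P=\sum_{i\in\mathcal I_P}h_{Pi}\theta_i,\qquad h_{Pi}=\langle T_0b_P,\theta_i\rangle,
\]
and define $h^*_P$ likewise from $T_0^*b^*_P$. If $\eta$ is small, these four functions are supported in $3P^\circ$, $\int b_P=|P^\circ|$, and
\begin{equation}\label{coarse}
\|b_P\|_p+\|h_P\|_p\lesssim|P|^{1/p},\qquad\|T_0b_P-h_P\|_\infty\lesssim1.
\end{equation}
The last bound holds because the kernel of $T_0$ is smooth and $|T_0b_P|\lesssim1$ off $2P^\circ$. The same estimates hold for the starred functions, with $q$. Moreover,
\begin{equation}\label{balance}
\sum_ih_{Pi}b^*_{Pi}=\langle T_0b_P,b^*_P\rangle=\sum_ib_{Pi}h^*_{Pi}.
\end{equation}
We also take $\eta$ so small that $\|T_0u\|_\infty\le|P|^{-1/p}\|u\|_p$ and $\|T_0^*u\|_\infty\le|P|^{-1/q}\|u\|_q$ for all our cubes $P$ and all $u$ orthogonal to every $\theta_i$.

It now suffices to find $V$ and, for each $Q$ with its cube $P$, finite sums $u,u^*$ of wavelets of scales below $\eta$, supported in $Q$, such that
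\begin{equation}\label{goal}
\begin{gathered}
\|u\|_p\lesssim|P|^{1/p},\qquad\|u^*\|_q\lesssim|P|^{1/q},\\
V(b_P+u)+h_P=0=V^*(b^*_P+u^*)+h^*_P\quad\text{on }Q.
\end{gathered}
\end{equation}
Indeed, $\tilde b_P=b_P+u$ then has integral $|P^\circ|\eqsim|Q|$ and satisfies $|(T_0+V)\tilde b_P|\lesssim1$ on $Q$, and similarly for $\tilde b_P^*=b_P^*+u^*$. The dependence on $Q$ will enter only in the final truncation.

\subsection*{Descent to a fine scale}
We call the basis functions \emph{nodes}. For a node $\psi$ of scale $2^{-k}\eta$, put
\[
e_\psi=2^{kN(1/r-1/2)}\psi,\qquad e^*_\psi=2^{kN(1/r'-1/2)}\psi.
\]
These systems are biorthogonal. Coefficients of unstarred functions refer to the $e_\psi$, and those of starred functions to the $e^*_\psi$. An \emph{edge} $\psi\to\psi'$ of weight $\gamma$ is the operator $\gamma\langle\cdot,e^*_\psi\rangle e_{\psi'}$. It maps $e_\psi$ to $\gamma e_{\psi'}$, and its adjoint maps $e^*_{\psi'}$ to $\gamma e^*_\psi$. The operator $V$ will be a finite sum of edges. At each point of the construction, the \emph{errors} of $\tilde b_P$ and $\tilde b^*_P$ are the coefficients of $V\tilde b_P+h_P$ and $V^*\tilde b^*_P+h^*_P$.

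Let $n$ be a large multiple of $4$, and $\delta=2^{-n}\eta$. For $i\in\bigcup_P\mathcal I_P$, put $\psi_{i,0}=\theta_i$, and let $\psi_{i,k}$ be a wavelet of scale $2^{-k}\eta$ located at $i$, for $1\le k\le n$. Join $\psi_{i,k-1}$ and $\psi_{i,k}$ by edges of weight $1$ in both directions. The sum $V_1$ of these edges has $L^2$ norm and kernel constant $O(1)$, uniformly in $n$. Indeed, each node lies on at most four edges, which join nearby nodes of adjacent scales.

Give $\tilde b_P$ the coefficients
\[
b_{Pi},\ -h_{Pi},\ -b_{Pi},\ h_{Pi},\ b_{Pi},\ \dots,\ h_{Pi},\ b_{Pi}
\]
at $\psi_{i,0},\dots,\psi_{i,n}$, and do the same for $\tilde b_P^*$. The only errors are then $h_{Pi}$ and $h^*_{Pi}$, at the nodes $\psi_{i,n}$. By \eqref{choice} and \eqref{coarse}, the terms added to $b_P$ have $L^p$ norm at most
\[
C\sum_k2^{-kN(1/p-1/r)}(\|b_P\|_p+\|h_P\|_p)\lesssim|P|^{1/p},
\]
and similarly for $b^*_P$ in $L^q$.

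\subsection*{Moving the errors out of the cubes}
All further nodes are previously unused wavelets of scale $\delta$. Each \emph{belongs} to just one of the functions $\tilde b_P$, $\tilde b^*_P$. That function has a large coefficient $\Lambda$ there, and all the others have coefficient zero.

For each $P$ and $i\in\mathcal I_P$, take nodes $a_{Pi}$ and $a^*_{Pi}$ next to $\psi_{i,n}$, belonging to $\tilde b_P$ and $\tilde b^*_P$ respectively. Add the edges
\[
a_{Pi}\to\psi_{i,n}\ \text{ of weight }-h_{Pi}/\Lambda,\qquad\psi_{i,n}\to a^*_{Pi}\ \text{ of weight }-h^*_{Pi}/\Lambda.
\]
This removes all errors at $\psi_{i,n}$. For each triple $(P,P',i)$ with $i\in\mathcal I_P\cap\mathcal I_{P'}$, it creates two new ones: the error $-b_{Pi}h^*_{P'i}/\Lambda$ of $\tilde b_P$ at $a^*_{P'i}$, and the error $-h_{Pi}b^*_{P'i}/\Lambda$ of $\tilde b^*_{P'}$ at $a_{Pi}$. An edge $a_{Pi}\to a^*_{P'i}$ of weight $b_{Pi}h^*_{P'i}/\Lambda^2$ removes the first and turns the second into $-\gamma/\Lambda$, where
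\[
\gamma=h_{Pi}b^*_{P'i}-b_{Pi}h^*_{P'i}.
\]

To the triple we now attach a \emph{path} of nodes $a_0=a_{Pi},a^*_1,a_1,a^*_2,\dots$, belonging alternately to $\tilde b_P$ and $\tilde b^*_{P'}$, with the edges
\[
a_{l-1}\to a^*_l\ \text{ of weight }\gamma/\Lambda^2,\qquad a_l\to a^*_l\ \text{ of weight }-\gamma/\Lambda^2.
\]
These edges affect only $\tilde b_P$ and $\tilde b^*_{P'}$. The errors cancel at every node of the path but the last. There we are left with the error $-\gamma/\Lambda$ of $\tilde b^*_{P'}$ if that node is unstarred, and with the error $\gamma/\Lambda$ of $\tilde b_P$ if it is starred. By \eqref{apart}, there are two cases.

\emph{Case $P=P'$.} We lead the paths of all $i\in\mathcal I_P$, inside $P$, to one common unstarred last node. Their errors add up to zero by \eqref{balance}.

\emph{Case $P\ne P'$.} Let $P_-$ be the smaller and $P_+$ the larger of the two cubes. The path runs from $i$ in the positive $x_1$-direction for a distance $5\ell(P_-)$. By \eqref{apart} it stays inside $P_+$. It leaves every cube $Q$ to which $P_-$ is assigned, through the face of $Q$ where $x_1$ is largest. We let it end with a node belonging to the function of $P_+$, so that this function has no error on the path. We arrange the nodes after $a_0$ in two parallel rows, one for each function. The row of $P_+$ is shifted ahead by a fixed multiple of $\delta$, so that the support of each of its nodes lies entirely beyond, in $x_1$, the supports of its neighbours on the path.

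For a cube $Q$ to which $P_-$ is assigned, we truncate the function of $P_-$ on this path: we delete its first node whose support is not contained in $Q$, and all its later nodes. Its only error on the path is now at the node immediately preceding the first deleted one. That node is in the row of $P_+$, so its support lies beyond that of the deleted node, and hence outside $Q$.

After these truncations, $\tilde b_P$ and $\tilde b^*_P$ are supported in $Q$, and the identities in \eqref{goal} hold.

\subsection*{Choice of the parameters}
The numbers $\gamma$ and the number of paths do not depend on $n$ or $\Lambda$. We can therefore choose the nodes distinct, for instance by giving each path its own rows, so that the following holds with some $C'$ independent of $n$ and $\Lambda$. There are at most $C'/\delta$ nodes of scale $\delta$, each lies on at most $C'$ edges, and each edge of $V-V_1$ joins nodes at distance at most $C'\delta$ and has weight at most $C'/\Lambda$ in absolute value.

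Fix $\Lambda$ so large that the $L^2$ norm and the kernel constant of $V-V_1$ are at most $1$, for all large $n$. The terms added to $\tilde b_P$ in the previous subsection have $L^p$ norm at most
\[
C''\Lambda\,2^{n/p}\,2^{-nN(1/p-1/r)},
\]
with $C''$ independent of $n$ and $Q$. For $\tilde b^*_P$ we have the same bound with $(q,r')$ in place of $(p,r)$. By \eqref{choice}, both tend to zero as $n\to\infty$. Thus \eqref{goal} holds for large $n$, and Theorem \ref{counter} is proved.\qed

\end{document}
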